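# A short proof of the density conjecture for Activated Random Walks, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary density of driven-dissipative Activated Random Walks on a large box converges to the critical density of the model on the lattice, with an exponential bound on the lower tail. The proof rests on one lemma: sending exiting particles back in, according to any fixed schedule, stochastically increases the number of particles that remain. The lemma follows from the minimum principle for superharmonic functions. The theorem was known on the line. Our proof is shorter, and it works in every dimension.

## 1. Introduction

Fix $d\ge1$, a sleep rate $\lambda\in(0,\infty)$, and a probability distribution $p$ on $\mathbb Z^d\setminus\{0\}$ whose support generates $\mathbb Z^d$. In Activated Random Walks, each active particle jumps at rate $1$, with steps of law $p$. An active particle alone on its site falls asleep at rate $\lambda$. It then stays still until another particle arrives and wakes it.

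There is a critical density $\rho_c$ such that an ergodic configuration of active particles with density $\rho$ almost surely fixates if $\rho<\rho_c$ and almost surely stays active if $\rho>\rho_c$ [RS, RSZ].

Let $V\subset\mathbb Z^d$ be finite. One step of the *driven-dissipative chain* adds an active particle at a uniform site of $V$ and runs the dynamics, killing the particles that leave $V$, until no particle is active. The stationary law is unique, because the state with a sleeper on every site can be reached from every state. Let $S_V$ be the number of particles under this law. Put $\Lambda_n=\{1,\dots,n\}^d$ and $S_n=S_{\Lambda_n}$. We write $\preceq$ for stochastic domination.

**Theorem.**

**(a)** *If $A$ and $B$ are disjoint finite sets, then $S_{A\cup B}\succeq S_A+S_B$, where the two summands are independent.*

**(b)** *$S_n/n^d\to\rho_c$ in probability. Moreover, for every $\rho<\rho_c$ there is $c>0$ such that $\mathbb P(S_n\le\rho n^d)\le e^{-cn^d}$ for all $n\ge1$.*

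### Previous results

The convergence in (b) is the *density conjecture*; see [LS2]. Hoffman, Johnson and Junge [HJJ1] proved it for the simple symmetric walk on $\mathbb Z$, with exponential bounds on both tails, by developing a theory of layer percolation.

The simplest proof I know of is Forien's [F2]. It gives (b) for nearest-neighbour walks on $\mathbb Z$, in three parts:

1. A sweeping argument shows that $S_{n+m+1}\succeq S_n+S_m$, so that $S_n/n$ has a limit.
2. A theorem of Rolla and Tournier [RT] shows that the limit is at least $\rho_c$.
3. The macroscopic flow theorem of a separate paper [F1], combined with a further three-stage toppling procedure, shows that the limit is at most $\rho_c$.

Parts 1 and 3 are specific to the line. The recent account in [JJM] lists these two one-dimensional proofs.

### What is new

A single lemma (Lemma 3) gives both superadditivity and the inequality $\mathbb ES_n\le\rho_cn^d$ for every $n$. No percolation process, sweeping procedure, subadditive limit theorem or macroscopic flow theorem is needed. The only result about the model that we quote is the standard description (1) of $\rho_c$ in terms of odometers. The proof of the Theorem occupies Sections 2–5.

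To my knowledge, (b) is new for $d\ge2$. Part (a) answers two questions of [F2]: it removes the "$+1$", and it holds in higher dimensions. Section 6 derives the two remaining theorems of [F2], namely the hockey stick theorem (in every dimension) and the ball theorem (on the line). Like [F2], we do not recover the exponential upper tail of [HJJ1].

Changing one instruction at a time and forcing an extra particle to walk are ideas used in [F2]. Postponing the topplings of one site is related to the weak stabilization of Stauffer and Taggi [ST]. Moving an extra particle by only one step at a time is related to the street-sweeper argument of [HJJM].

## 2. Stacks of instructions

This section is standard [RS, R, LL]. We include proofs, partly because we will add auxiliary sites to the lattice.

Take any finite set of sites. Each site carries an infinite stack of instructions. An instruction is either *sleep* or *jump to $z$*, where $z$ is a site or the cemetery $\dagger$. A jump to $\dagger$ is called a *kill*.

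To *topple* a nonempty site, wake its particle if it is asleep, and execute the first unused instruction of its stack. A sleep instruction has an effect only if the site holds exactly one particle. A jump moves one particle, which wakes any sleeper at its destination. The toppling is *legal* if the site held an active particle, and *forced* otherwise. A site with no active particle is *stable*.

**All initial configurations below consist of active particles.**

**Lemma 1 (least action).** *Let $\alpha$ and $\beta$ be finite toppling sequences from the same initial configuration. If $\alpha$ makes every site stable and $\beta$ is legal, then every instruction used by $\beta$ is used by $\alpha$.*

*Proof.* A site holds a sleeper exactly when it holds one particle and the last instruction used there was a sleep. Suppose that $\beta$ is about to use, for the first time, an instruction not used by $\alpha$, say at $x$. Then $x$ has used the same instructions as at the end of $\alpha$, and has received no more particles. So $x$ is stable, and toppling it is not legal. ∎

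Hence all legal stabilizing sequences use the same instructions and give the same final configuration. This is the *abelian property*. We call the remaining particles the *survivors*. We will use three facts.

- **Forcing.** A stabilizing sequence that includes forced topplings leaves at most as many particles as a legal one. Indeed, it uses at least as many kills.
- **Idle particles.** A legal sequence stays legal if extra particles are added at the start. Its result is the old result with those active particles added.
- **Freshness.** Suppose that the stacks are independent, each is i.i.d., and we topple without looking at unused instructions. Then the unused instructions have their original law and are independent of the past.

On $\mathbb Z^d$ we take all instructions independent. An instruction at $x$ is a sleep with probability $\lambda/(1+\lambda)$, and a jump to $y$ with probability $p(y-x)/(1+\lambda)$. To stabilize a configuration $\eta$ in a finite set $V$, restrict $\eta$ to $V$ and treat jumps out of $V$ as kills. This ends almost surely, since a $p$-walk leaves $V$.

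Let $\|\eta\|_V$ be the initial number of particles in $V$, let $N_V(\eta)$ be the number of survivors, and let $u_V(x)$ be the number of instructions used at $x$. By Lemma 1, $u_V$ increases with $V$. Put $u=\sup_Vu_V$.

For an i.i.d. Poisson$(\rho)$ configuration independent of the stacks, the probability of fixation equals $\mathbb P(u(0)<\infty)$ [RS; R, Section 2]. So, almost surely,
$$
u<\infty\ \text{ everywhere if }\rho<\rho_c,\qquad u=\infty\ \text{ everywhere if }\rho>\rho_c. \tag{1}
$$

**Lemma 2 (exact sampling, Levine and Liang [LL]).** *If $\eta\ge1$ on $V$, then $N_V(\eta)$ has the law of $S_V$.*

*Proof.* Keep one particle on each site and walk the others out of $V$, one at a time. A walker is never alone, so this is legal and nobody falls asleep. By freshness, the stabilization of $\eta$ has the same law $\pi$ as the stabilization of the constant configuration $1$.

Now take $\eta=1+\mathbf 1_{\{x\}}$, and first stabilize $1$ with the extra particle idle. This shows that adding a particle at $x$ and stabilizing preserves $\pi$. So $\pi$ is the stationary law. ∎

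## 3. The recycling lemma

Consider a finite set $V$ of *ordinary sites* and a finite set $G$ of *gates*.

- The instructions at ordinary sites are independent. At $x\in V$, an instruction is a sleep with probability $\lambda/(1+\lambda)$. Otherwise it is a jump, whose destination has some law $Q(x,\cdot)$ on $V\cup G\cup\{\dagger\}$. We assume that the $Q$-chain leaves $V$ almost surely from every starting point.
- The stacks at the gates are deterministic. They contain only jumps, with arbitrary destinations in $V\cup G\cup\{\dagger\}$.

Fix an initial configuration of active particles on $V\cup G$.

**Lemma 3 (recycling).** *Suppose that this system stabilizes almost surely, and let $N$ be its number of survivors. Let $N^\dagger$ be the number of survivors when every gate instruction is replaced by a kill. Then $N\succeq N^\dagger$.*

*Proof.* If we replace all but the first $J$ instructions of each gate by kills, the number of survivors converges almost surely to $N$ as $J\to\infty$. So we may assume that all but finitely many gate instructions are kills. Every such system stabilizes almost surely, because particles enter $V$ only finitely often and the $Q$-chain leaves $V$.

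Fix an integer $k$ and one gate instruction $I$. Let $h(z)$ be the probability of at least $k$ survivors when $I$ is changed to "jump to $z$". We claim that
$$
h(y)\ \ge\ \sum_zQ(y,z)\,h(z)\qquad\text{for every }y\in V. \tag{2}
$$

By the abelian property, we may compute $h$ with a toppling order that depends on $y$. Topple legally, but **topple $y$ only when every other site, gates included, is stable**. Stop when the system is stable or when $I$ is about to be used. This run does not depend on the destination of $I$. If a particle falls asleep at $y$, then the whole system is stable and the run ends. Therefore, if the run reaches $I$, there is no sleeper at $y$.

Now let $I$ point to $y$. If the run reaches $I$, execute it. Then topple $y$, by force if necessary, until a jump instruction appears. Its destination $Z$ has law $Q(y,\cdot)$ and is independent of the run. The particle woke nobody at $y$, so the configuration is now exactly what it would have been had $I$ pointed to $Z$. The same gate instructions have been used, and the ordinary stacks are fresh.

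Finish the stabilization legally. When the run does not reach $I$, the destination of $I$ is irrelevant. So the whole procedure leaves at least $k$ particles with probability $\sum_zQ(y,z)h(z)$. Forcing cannot increase the number of particles left, and (2) follows.

By (2), $h$ is a bounded supermartingale along the $Q$-chain stopped on leaving $V$. Hence
$$h(y)\ge\min_{z\in G\cup\{\dagger\}}h(z)\qquad\text{for every }y\in V.$$
In other words, a gate instruction that points into $V$ can be redirected to a gate or to $\dagger$ without increasing the probability of at least $k$ survivors.

Do this in turn for each of the finitely many gate instructions that point into $V$. In the resulting system no gate sends a particle into $V$, so the number of survivors is $N^\dagger$. Thus $\mathbb P(N\ge k)\ge\mathbb P(N^\dagger\ge k)$. ∎

**Proof of Theorem (a).** Start with one particle on each site of $V=A\cup B$. Give each $y\in V$ a gate $y'$, all of whose instructions point to $y$. Divert to $y'$ every jump to $y$ that crosses between $A$ and $B$. These detours change nothing, so $N=N_V(1)$. When the gates kill, $A$ and $B$ evolve separately, so $N^\dagger=N_A(1)+N_B(1)$, with independent summands. Apply Lemmas 3 and 2. ∎

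The lemma also contains a known monotonicity property. For configurations $\xi\le\eta$ of active particles,
$$
N_V(\xi)\ \preceq\ N_V(\eta)\ \preceq\ S_V. \tag{3}
$$
For the first inequality, start the surplus particles $\eta-\xi$ on a gate that sends them to their places. For the second, compare $\eta$ with $\eta+1$ and use Lemma 2.

## 4. The upper bound

We lend one particle to each site, which fills the box, and later take the loans back. A supercritical system repays almost all of them.

**Proposition 4.** *For every $m\ge1$, $\ \mathbb ES_m\le\rho_c\,m^d$.*

*Proof.* Let $\rho>\rho_c$ and $\delta\in(0,1)$. Let $\eta$ be i.i.d. Poisson$(\rho)$, and *mark* each jump instruction independently with probability $\delta$. Let $n$ be a multiple of $m$, and tile $V=\Lambda_n$ by translates of $\Lambda_m$.

Give each $y\in V$ a gate $y'$ that **kills the first particle it receives and sends all later ones to $y$**. Divert a jump to $y$ to the gate $y'$ if the jump is marked or comes from another tile. Start from $\eta+1$ on $V$. Each particle follows a $p$-walk for as long as it moves, so this system stabilizes almost surely. Let $N$ be its number of survivors. We bound $\mathbb EN$ from both sides.

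*From below.* When the gates always kill, the tiles evolve separately. Let $s(\delta)$ be the expected number of survivors when $\eta+1$ is stabilized in $\Lambda_m$ with marked jumps treated as kills. Lemma 3, applied conditionally on $\eta$, gives
$$
\mathbb EN\ \ge\ (n/m)^d\,s(\delta). \tag{4}
$$

*From above.* Take a legal sequence that stabilizes $\eta$ in $V$ in the original model. Perform it in the system with gates, toppling each gate as soon as it receives a particle. The lent particle at $y$ stays idle until $y'$ kills a particle, and then takes that particle's place. Thus, after each step, the configuration is that of the original model with one active particle added at each site whose gate is still unused. In particular, all these topplings are legal.

Let $U_n$ be the number of sites $y\in V$ such that this sequence uses no marked jump to $y$. We started with $\|\eta\|_V+n^d$ particles, and the gates have already killed at least $n^d-U_n$ of them. Therefore
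$$
\mathbb EN\ \le\ \rho n^d+\mathbb EU_n. \tag{5}
$$

Let $\varepsilon_r$ be the probability that stabilizing $\eta$ in $[-r,r]^d$ uses no marked jump to $0$. Almost surely some stack contains such a jump, and by (1) it is used once $r$ is large enough. So $\varepsilon_r\to0$. Since $u_V$ increases with $V$, each $y$ with $y+[-r,r]^d\subset V$ is counted in $U_n$ with probability at most $\varepsilon_r$. Hence $\mathbb EU_n=o(n^d)$.

Letting $n\to\infty$ in (4) and (5) gives $s(\delta)\le\rho m^d$. The stabilization of $\eta+1$ in $\Lambda_m$ in the original model uses finitely many instructions. As $\delta\to0$, the probability that any of them is marked tends to $0$. So $s(\delta)\to\mathbb EN_{\Lambda_m}(\eta+1)$, which equals $\mathbb ES_m$ by Lemma 2. Finally let $\rho\downarrow\rho_c$. ∎

## 5. The lower bound and the end of the proof

The next statement is known [RT]. On the line it is immediate. For the general case we give a short second-moment argument, in the spirit of Amir and Gurel-Gurevich [AG].

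**Proposition 5.** *If $\eta$ is i.i.d. Poisson$(\rho)$ with $\rho<\rho_c$, then $N_{\Lambda_n}(\eta)/n^d\to\rho$ in probability.*

*Proof.* Put $V=\Lambda_n$, and let $M_n$ be the number of particles killed. By the law of large numbers, it suffices to show that $M_n/n^d\to0$ in probability.

*Nearest-neighbour walks on $\mathbb Z$.* Here $M_n\le u(1)+u(n)$. Both terms have the law of $u(0)$, which is finite by (1).

*General case.* Stabilize using a fixed rule to choose which site topples and which particle jumps. Each jump is a fresh $p$-step. So we may equivalently give each particle of $\eta$, on all of $\mathbb Z^d$, an independent infinite $p$-walk from which it takes its jumps.

Fix $T\ge1$. Let $R(x)$ be the average, over $t=0,\dots,T-1$, of the number of these walks that are at $x$ after $t$ steps. Each of these numbers is Poisson$(\rho)$, so $\mathbb E[R(x)^2]\le\rho+\rho^2$ by convexity.

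Let $K$ be the number of particles that make at least $T$ jumps during the stabilization. Counting their first $T$ jumps by site of departure gives
$$
K\ \le\ \sum_{x\in V}\min\Big(\frac{u_V(x)}T,\,R(x)\Big)\ \le\ \sum_{x\in V}\Big(T^{-1/2}+R(x)\,\mathbf 1\{u_V(x)>\sqrt T\}\Big).
$$
Any killed particle not counted in $K$ has a walk that starts in $V$ and leaves $V$ within $T$ steps. For fixed $T$, the expected number of such walks is $o(n^d)$. By the Cauchy–Schwarz inequality,
$$
\limsup_{n\to\infty}\frac{\mathbb EM_n}{n^d}\ \le\ T^{-1/2}+\sqrt{(\rho+\rho^2)\,\mathbb P\big(u(0)>\sqrt T\big)}.
$$
By (1), the right side tends to $0$ as $T\to\infty$. ∎

**Proof of Theorem (b).** Put $X_n=S_n/n^d\in[0,1]$. By (3) and Proposition 5, $\mathbb P(X_n\le\rho)\to0$ for every $\rho<\rho_c$. Hence $\rho_c\le1$ and $\mathbb E(\rho_c-X_n)_+\to0$. Proposition 4 gives $\mathbb EX_n\le\rho_c$, so
$$
\mathbb E|X_n-\rho_c|\ \le\ 2\,\mathbb E(\rho_c-X_n)_+\ \longrightarrow\ 0.
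$$

Now let $\rho<\rho_c$, and choose $m$ with $\mathbb ES_m>\rho m^d$. By (a), $S_n$ dominates a sum of $\lfloor n/m\rfloor^d$ independent copies of the bounded variable $S_m$. Hoeffding's inequality gives $c>0$ such that $\mathbb P(S_n\le\rho n^d)\le e^{-cn^d}$ for all large $n$.

For each of the finitely many remaining $n$, this probability is less than $1$. Indeed $\rho<1$, and all particles of the configuration $1$ may fall asleep without moving. Decreasing $c$ therefore covers every $n\ge1$. ∎

## 6. The hockey stick and the ball

The next two statements were proved on the line in [HJJ2] and [HJJ1] respectively, and again in [F2]. We follow the outline of [F2], whose spreading argument comes from [LS1], but we need nothing from [F1].

**Corollary 6 (hockey stick).** *Let $Y_t$ be the number of particles after $t$ steps of the driven-dissipative chain on $\Lambda_n$, started empty. For every $\rho>0$, $\ Y_{\lceil\rho n^d\rceil}/n^d\to\min(\rho,\rho_c)$ in probability.*

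*Proof.* By the abelian property, we may add all $t$ particles at the start. By (3), $Y_t$ is stochastically increasing in $t$, and $Y_t\preceq S_n$. Also $Y_t\le t$. With the Theorem, this gives the upper bound.

For the lower bound, put $t=\lceil\rho n^d\rceil$ and take $0<a<b<\min(\rho,\rho_c)$. Let $T$ be an independent Poisson$(bn^d)$ variable. Then $Y_T$ has the law of $N_{\Lambda_n}(\eta)$ with $\eta$ i.i.d. Poisson$(b)$. By monotonicity and Proposition 5,
$$
\mathbb P(T\le t)\,\mathbb P(Y_t\le an^d)\ \le\ \mathbb P(Y_T\le an^d)\ \longrightarrow\ 0.
$$
Since $\mathbb P(T\le t)\to1$, the result follows. ∎

**Corollary 7 (ball).** *Let $d=1$, with nearest-neighbour jumps and $p(1),p(-1)>0$. Start with $k$ active particles at $0$ and none elsewhere, and let $A_k$ be the set of sites ever visited. Then $k/|A_k|\to\rho_c$ in probability.*

*Proof.* The set $A_k$ is an interval containing $0$. For a finite interval $I\ni0$, we have $A_k\subset I$ exactly when stabilizing in $I$ kills no particle. Note also that $\rho_c\ge\mathbb ES_1>0$.

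*The aggregate is not too small.* Let $\rho>\rho'>\rho_c$, put $\ell=\lfloor k/\rho'\rfloor$, and take $k$ large. If $|A_k|\le k/\rho$, then $A_k$ lies in an interval $I\ni0$ of $\ell$ sites whose left end is a multiple of $\ell-\lfloor k/\rho\rfloor$. The number of such intervals is bounded as $k\to\infty$. For each of them, (3) and the Theorem give
$$\mathbb P(A_k\subset I)\le\mathbb P(S_\ell\ge k)\to0.$$

*A subcritical system leaves sites unvisited.* Let $\eta$ be i.i.d. Poisson$(\rho)$ with $0<\rho<\rho_c$. We show that $\mathbb P(u(0)=0)>0$. For every $L$, stabilizing in $[1,L]$ sends at most $u(1)<\infty$ particles to the left, and the mirror statement also holds. So, for a large enough $m$, the following independent events all have positive probability:

- for every $L>m$, stabilizing in $[m+1,L]$ sends at most $m$ particles to the site $m$;
- for every $L>m$, stabilizing in $[-L,-m-1]$ sends at most $m$ particles to the site $-m$;
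- $\eta=0$ on $[-m,m]$, and at each $x$ with $0<|x|\le m$ the first $2m$ instructions alternate "sleep" and "jump towards $0$", in that order.

On their intersection, stabilize $[-L,L]$ by treating the two outer intervals first and then working inwards. Each inner site that receives particles keeps one and passes the others on. No particle reaches $0$, so $u(0)=0$.

By the ergodic theorem, the set $D=\{x:u(x)=0\}$ almost surely has positive density in both directions. For $a\le0\le b$, let $a'<a$ and $b'>b$ be the nearest points of $D$. Then $a'/a\to1$ as $a\to-\infty$, and $b'/b\to1$ as $b\to\infty$. With the strong law of large numbers for $\eta$, this gives, almost surely,
$$
L_k:=\max\Big\{b'-a'\ :\ a\le0\le b,\ \sum_{a<x<b}\eta(x)\le k\Big\}\ \le\ \frac k\rho+o(k). \tag{6}
$$

*The aggregate is not too large.* Take $\eta$ as above, independent of the stacks. Force the $k$ particles to walk one at a time. Park each of them, still active, at the first site $x$ it finds with fewer than $\eta(x)$ parked particles. Let $[a,b]$ be the visited interval. Every site strictly inside it was left by some walker and is therefore full, so $\sum_{a<x<b}\eta(x)\le k$.

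The unused stacks are fresh and independent of $\eta$. Define $D$ and $L_k$ from $\eta$ and these stacks; this does not change the law of $L_k$. The parked configuration is at most $\eta$, so a legal sequence stabilizing it in $(a',b')$ is also legal for $\eta$. That sequence sends no particle to $a'$ or $b'$, since both lie in $D$.

We have thus stabilized the $k$ particles in $(a',b')$ without a kill, using some forced topplings. By Lemma 1, $A_k\subset(a',b')$, so $|A_k|\le L_k$. By (6), $\mathbb P(|A_k|>(1+\varepsilon)k/\rho)\to0$ for every $\varepsilon>0$. Let $\rho\uparrow\rho_c$. ∎
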